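\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Al}{\mathcal{A}}
\newcommand{\core}{\mathfrak{c}}
\newcommand{\mSh}{\mathfrak{Sh}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\ms}{\operatorname{SS}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\eps}{\varepsilon}

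\begin{document}

\title{Legendrians without sheaves of spectra are stably loose}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be a closed connected Legendrian submanifold of standard contact $\R^{2n+1}$. We show that $\Lambda\times\R^k$ is loose for some $k$ if and only if every sheaf of spectra with microsupport in $\Lambda$ is constant. Thus the sheaf-theoretic form of Legendrian contact homology, taken over the sphere spectrum, is the only obstruction to stable looseness. Nothing is assumed about the topology or the Maslov class of $\Lambda$.

As an application we prove the corresponding statement for stably framed Weinstein domains. In particular, the microsheaf category over the sphere spectrum of a contractible Weinstein domain $X$ vanishes if and only if $X\times T^*Q$ is flexible for some closed manifold $Q$.
\end{abstract}

\maketitle

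\section{Introduction}

A \emph{Weinstein domain} of dimension $2n$ is built from handles of index at most $n$. Handles of index below $n$ obey an $h$-principle, so the symplectic topology is carried by the Legendrian link along which the top handles are attached. There are two main ways to study this link. One is to compute its \emph{Chekanov--Eliashberg DGA}, which determines the symplectic homology of the domain \cite{BEE}. Karlsson \cite{Ka} reduced this computation, for a class of attaching links in higher dimensions, to computations in $1$-jet spaces. The other is to find a zigzag in the link. Legendrians that contain a wide enough zigzag are called \emph{loose}, and Murphy \cite{Mu} classified them by their formal data. Domains with loose attaching links are called \emph{flexible}, and they too are classified by formal data \cite{CE}.

The DGA of a loose Legendrian is acyclic, and the wrapped Fukaya category of a flexible domain is zero. A basic question is to what extent the converse holds; see \cite{Ek,MS}. It asks whether the invariants see all of the rigidity. The answer depends on the coefficients: Murphy and Siegel \cite{MS} found non-flexible domains whose symplectic homology vanishes unless it is twisted. Lazarev and Sylvan \cite{LS} constructed Legendrians whose DGA vanishes at prescribed primes. With Tanaka \cite{LST} they showed that such constructions behave like algebraic localizations once one works up to subcritical handles and products with $T^*D^k$. The criteria for looseness known to us, such as those in \cite{Mu,MNPS,CMP}, all start from a geometric hypothesis.

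In this paper we derive looseness from the vanishing of an invariant. We use the sheaf-theoretic model of the invariant, because it is available over the sphere spectrum. Regard $\R^{2n+1}=J^1(\R^n)$ as an open subset of the cosphere bundle of $\R^{n+1}$, and let $\Sh_\Lambda$ be the category of sheaves of spectra on $\R^{n+1}$ whose microsupport at infinity lies in $\Lambda$. No finiteness or boundedness is imposed on the stalks. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\Lambda\subset J^1(\R^n)$, $n\ge1$, be a closed connected Legendrian submanifold. The following are equivalent.
\begin{enumerate}
\item Every sheaf in $\Sh_\Lambda$ is constant.
\item $\Lambda\times\R^k\subset J^1(\R^{n+k})$ is loose for some $k$, and hence for all large $k$.
\item The front spin $\Sigma_k\Lambda\cong\Lambda\times S^k\subset J^1(\R^{n+k})$ is loose for some $k\ge1$, and hence for all large $k$.
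\end{enumerate}
\end{theorem}

The theorem also holds for links, one component at a time. The implication from (1) to (2) holds for singular Legendrians as well, see Theorem \ref{thm:sheet}. Note that the product with $\R^k$ retains every sheaf on $\Lambda$. In this respect it differs from the product of a Weinstein domain with $\C$, which always destroys the invariants.

Condition (1) says that a single ring spectrum is zero. Let $\Al(\Lambda)$ be the endomorphism ring of the object of $\Sh_\Lambda$ that corepresents the microstalk at a point of $\Lambda$. Under the usual grading assumptions, its analogue over $\Z$ is the wrapped Floer algebra of a linking disk \cite{GPS}, that is, the Chekanov--Eliashberg DGA with loop space coefficients \cite{AE}. The nilpotence theorem gives a complete list of the coefficients that have to be tested.

\begin{corollary}\label{cor:morava}
The conditions of Theorem \ref{thm:main} hold if and only if $MU\wedge\Al(\Lambda)=0$, and if and only if $K(h)\wedge\Al(\Lambda)=0$ for the Morava $K$-theories $K(h)$, $0\le h\le\infty$, at all primes. If $\Al(\Lambda)$ is bounded below, they hold if and only if $H\Z\wedge\Al(\Lambda)=0$.
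\end{corollary}

As an application we treat Weinstein domains. Let $X$ be \emph{stably framed}, meaning that $TX$ is stably trivialized as a complex vector bundle. Nadler and Shende \cite{NS} define a category $\mSh(X)$ of microsheaves of spectra on the core of $X$. Its analogue over $\Z$ is the category of modules over the wrapped Fukaya category \cite{GPS}.

\begin{theorem}\label{thm:weinstein}
Let $X$ be a stably framed Weinstein domain. Then $\mSh(X)=0$ if and only if there is a closed stably framed manifold $Q$ such that $X\times T^*Q$ becomes flexible after attaching subcritical handles over which the framing extends. If $X$ is contractible, then $\mSh(X)=0$ if and only if $X\times T^*Q$ is flexible for some closed manifold $Q$. In both cases $Q$ can be taken to be a product of two spheres.
\end{theorem}

Here and below, flexibility is understood up to Weinstein homotopy. The subcritical handles remove the twisted coefficient systems used in \cite{MS}. Our proof gives no bound on $k$ or on $\dim Q$. It does not decide whether one can take $k=0$ when $n\geq2$.

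The proof of Theorem \ref{thm:main} has three steps. First, if there are no sheaves, then wrapping a small sphere that links $\Lambda$ kills its continuation map in finite time. This step adapts an argument of Kuo \cite{Ku}. Second, we represent the wrapping by generating families with many variables. Since we work over the sphere spectrum, the Freudenthal theorem turns the algebraic null-homotopy into a homotopy of maps between sublevel sets. A mapping cone construction for functions then turns this homotopy into a Legendrian isotopy in the complement of $\Lambda\times\R^k$. Third, we show that such an isotopy forces looseness. The comparison between the cones of the identity and of zero is suggested by \cite{LS}. The third step is related to the surgery arguments in \cite{CMP,LS}, although it uses no surgery. The use of stable Morse theory in Legendrian topology goes back to \cite{EG}.

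\subsection*{Outline}
Section \ref{sec:background} collects what we need about loose Legendrians, sheaves and generating families. In Section \ref{sec:isotopy} we state a more general form of Theorem \ref{thm:main} and deduce it from a criterion for looseness. The criterion is proved in Section \ref{sec:chart}. In Section \ref{sec:weinstein} we prove Theorem \ref{thm:weinstein}.

\section{Background}\label{sec:background}

\subsection{Notation}
The space $J^1(Q)=T^*Q\times\R$ has the contact form $dz-p\,dq$. The $1$-jet of a function $f$ is written $j^1f$. Fiberwise subtraction of $j^1f$ is a contactomorphism, and $\Lambda-j^1f$ denotes the image of $\Lambda$. If $\Lambda$ is a subset of a contact manifold $V$, then $\Lambda\times Q\subset V\times T^*Q$ is its product with the zero section. The letter $\chi$ is reserved for cutoff functions, and $\bS$ is the sphere spectrum.

\subsection{Loose Legendrians}
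Let $\Lambda$ be a closed subset of a contact manifold. A \emph{sheet} of $\Lambda$ is a connected component of the set of points near which $\Lambda$ is a Legendrian submanifold. A sheet $S$ is \emph{loose} if it has a loose chart, in the sense of \cite{Mu}, that is disjoint from $\Lambda\setminus S$. It is \emph{stably loose} if $S\times\R^k$ is a loose sheet of $\Lambda\times\R^k$ for some $k$.

A \emph{zigzag} is a Legendrian arc $\gamma$ that runs from one side of a closed box $C\subset J^1(\R)$ to the opposite side, and whose front has two cusps and no double points. We use the following facts from \cite{Mu}, \cite{MNPS} and \cite[Chapter 7]{CE}.

\begin{itemize}
\item[(L1)] Let $Z$ be a closed manifold of positive dimension and $U\subset T^*Z$ any neighborhood of the zero section. Then $\gamma\times Z$ is loose in $C\times U$.
\item[(L2)] If $S$ is loose, so is $S\times I$ for any open interval $I$. A loose chart meets $S$ in a disk, and a contact isotopy preserving $\Lambda$ moves this disk into any given open subset of $S$.
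\item[(L3)] Let $S$ be a loose component of a closed Legendrian link. Near a smooth point of its front, create a cusp edge and push one branch through the other over a domain of Euler characteristic zero. This can be done in an arbitrarily small neighborhood. It preserves the formal class and looseness, so by the $h$-principle it preserves the isotopy class of the link.
\end{itemize}

Suppose that $\Lambda\subset J^1(\R^n)$ is compact and has been translated to lie over $\{x_1>1\}$. Polar coordinates identify $\{x_1>0\}\times S^k$ with an open subset of $\R^{k+1}_r\times\R^{n-1}$, where $x_1=|r|$. The \emph{front spin} $\Sigma_k\Lambda\subset J^1(\R^{n+k})$ is the image of $\Lambda\times S^k$, see \cite{EES,Go}.

\begin{lemma}\label{lem:spin}
If $S\times\R^k$ is loose, so is $\Sigma_kS$. If $\Sigma_kS$ is loose, so is $S\times\R^{k+1}$.
\end{lemma}

\begin{proof}
The first claim follows from the inclusion $\R^k\subset S^k$. For the second, let $\nu(r)$ be a smooth function that equals $|r|$ for $|r|\ge1/2$ and is at most $1/2$ elsewhere. The hypersurface $\{x_1=\nu(r)\}\subset\R^n_x\times\R^{k+1}_r$ is a copy of $\R^{n+k}$. Choose a transverse vector field which is tangent to the $\R^{k+1}$-factor where $x_1\ge3/4$. In the resulting tubular neighborhood $\R^{n+k}\times I$, the set $\Lambda\times\R^{k+1}$ equals $\Sigma_k\Lambda\times I$. Now use (L2).
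\end{proof}

\subsection{Sheaves of spectra}
Let $M=\R^n_x\times\R_z$. We identify $(x,p,z)\in J^1(\R^n)$ with the ray through $p\,dx-dz$. The microsupport of a sheaf is $\ms(\cF)\subset T^*M$, and $\ms^\infty(\cF)$ is the corresponding set of rays. The following results of \cite{KS,GKS} hold for sheaves of spectra; see \cite{RS}, \cite{NS} and \cite[Sections 2 and 3]{Ku}.

\begin{itemize}
\item[(S1)] Microsupports satisfy the usual bounds for proper direct images and for inverse images by submersions \cite[5.4.4, 5.4.5]{KS}. The sheaves with microsupport in a given closed cone are closed under colimits. Along a sheet of $\Lambda$, the microstalk of $\cF\in\Sh_\Lambda$ is locally constant, and it is nonzero exactly on $\ms^\infty(\cF)$.
\item[(S2)] If $\ms^\infty(\cF)\cap\ms^\infty(\cG)=\emptyset$, then $\ms(\sHom(\cF,\cG))\subset\ms(\cG)-\ms(\cF)$. If in addition $\cF$ is cohomologically constructible, then $\cF^\vee\otimes\cG\to\sHom(\cF,\cG)$ is an equivalence, where $\cF^\vee=\sHom(\cF,\bS)$ \cite[5.4.14]{KS}.
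\item[(S3)] Let $\phi_t$ be a contact isotopy of $S^*M$ with homogeneous Hamiltonian $\widehat H_t$. Every sheaf $\cF_0$ on $M$ extends uniquely to a sheaf on $M\times\R$ whose nonzero microsupport consists of covectors $\xi-\widehat H_t(\xi)\,dt$ with $\xi\ne0$. Its slices satisfy $\ms^\infty(\cF_t)=\phi_t(\ms^\infty(\cF_0))$ \cite[3.7, 3.12]{GKS}.
\item[(S4)] If the $dt$-component of the microsupport of a sheaf on $M\times\R$ is nonpositive, there are natural \emph{continuation maps} $\cF_t\to\cF_{t'}$ for $t\le t'$, compatible with composition. If they are all equivalences, the sheaf is pulled back from $M$.
\end{itemize}

The next lemma is the standard reason why loose Legendrians carry no sheaves, compare \cite{STZ}.

\begin{lemma}\label{lem:fish}
Suppose that, in some open set, the front of $\Lambda$ is the product of a disk with a cusp whose two branches go on to cross once. Then every $\cF\in\Sh_\Lambda$ has zero microstalk along these branches.
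\end{lemma}

\begin{proof}
Let $A$ and $A'$ be the stalks below and above the front. Let $B$ and $B'$ be the stalks between the branches on the two sides of the crossing. At the cusp, the microsupport condition says that $A\to B\to A'$ is an equivalence. At the crossing it says that $A'$ is the pushout of $B\leftarrow A\to B'$. Hence $0=A'/A=B/A\oplus B'/A$, and $B/A$ is the microstalk.
\end{proof}

\subsection{Generating families}
Let $T$ be a manifold and $U\subset T\times\R^k$ an open set, with projection $\pi\colon U\to T$. For $O\subset T$ open, let $h_U(O)$ be the simplicial set of continuous sections of $\pi$ over $O$. This is a sheaf of spaces, because a partition of unity makes the realization of the \v Cech nerve of a cover of $O$ fiber homotopy equivalent to $O$. Since $U$ is open, the stalks of $h_U$ are the homotopy types of the fibers of $\pi$. Equivalences of sheaves on a manifold are detected on stalks. It follows that $h_U$ commutes with pullback, and that the diagonal section induces an equivalence $\pi_!\bS_U[k]\simeq\Sigma^\infty_+h_U$.

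\begin{lemma}\label{lem:freud}
Suppose that $\pi$ has a base section and $(j-1)$-connected fibers, and that $\dim T\le2j-2$. A section whose class in $\pi_0\Gamma(T,\Sigma^\infty h_U)$ is zero is homotopic, through sections, to the base section.
\end{lemma}

\begin{proof}
By the Freudenthal theorem, the map $h_U\to\Omega^\infty\Sigma^\infty h_U$ has $(2j-2)$-connected fibers on stalks. So the paths from our section to the base section that lift a given null-homotopy form a sheaf with $(2j-3)$-connected stalks. Since $2j-3\ge\dim T-1$, this sheaf has a global section by \cite[Theorem 7.2.3.6]{Lu}.
\end{proof}

For a function $F(x,y)$ on $\R^n\times\R^k$ we put
\[
L_F=\{(x,\partial_xF,F):\partial_yF=0\}\subset J^1(\R^n).
\]
Then $L_F\cap\Lambda=\emptyset$ if and only if $j^1F\cap(\Lambda\times\R^k)=\emptyset$. A \emph{standard family} is a function
\[
F(x,y)=y_1+b(x,y)+\beta(|y|^2).
\]
Here $b$ is smooth on $S^n\times\R^k\supset\R^n\times\R^k$ and supported in $\{|y|<R\}$, the function $\beta\ge0$ is convex and vanishes exactly on $(-\infty,R^2]$, and $-R$ lies below all fiber critical values of $y_1+b$. Such an $F$ is proper and bounded below on each fiber. Its fiber critical points are those of $y_1+b$, together with a nondegenerate global minimum $y_*$. The point $y_*$ and its value $z_*<-R$ do not depend on $x$. We say that $F$ \emph{generates} a Legendrian $L$ if the remaining fiber critical set is cut out transversely and maps diffeomorphically onto $L$. In a path of standard families, $R$ and $\beta$ are fixed.

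Over $\{z>z_*\}\subset M$ the open set $U_F=\{(x,z,y):F(x,y)<z\}$ has the base section $y_*$. Put
\[
\cF_F=\Sigma^\infty h_{U_F}.
\]
This sheaf vanishes for $z\le-R$, and we extend it by zero to $M$. A path $F_t$ defines in the same way a sheaf on the product of $M$ with an interval. By the bound for proper direct images, its nonzero microsupport consists of positive multiples of the covectors
\begin{equation}\label{eq:ss}
\partial_xF_t\,dx-dz+\partial_tF_t\,dt\quad\text{at }(x,F_t(x,y),t),\qquad\text{where }\partial_yF_t=0,\ y\ne y_*.
\end{equation}
If $\partial_tF_t\le0$, its continuation maps are induced by the inclusions $U_{F_t}\subset U_{F_{t'}}$.

\section{From sheaves to Legendrian isotopies}\label{sec:isotopy}

In this section we prove the following form of the main theorem. One geometric statement, Proposition \ref{prop:criterion}, is left for Section \ref{sec:chart}.

\begin{theorem}\label{thm:sheet}
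Let $\Lambda\subset J^1(\R^n)$, $n\ge1$, be a compact set, and let $a$ be a point of a sheet $S$. If $a\notin\ms^\infty(\cG)$ for every $\cG\in\Sh_\Lambda$, then $S$ is stably loose.
\end{theorem}

\subsection{Preliminary assumptions}
By (S3) we may move $\Lambda$ by a contact isotopy. So we assume that $\Lambda$ equals $j^1\varphi$ near $a$, for a function $\varphi$ defined near the base point $x_a$ of $a$. We also assume that $\Lambda$ lies over the interior of a closed ball $B\subset\{x_1>1\}$. Fix $c$ such that $|z|<c$ on $\Lambda$. All standard families below have $R>c$.

Choose a function $f_0(x,v)$ on $S^n\times\R$ that equals $v$ for large $|v|$, equals
\[
\varphi(x)+\tfrac13v^3+(1+v)|x-x_a|^2
\]
near $(x_a,0)$, and has $\partial_vf_0>0$ at all points other than $(x_a,0)$. Put $f_\delta=f_0-\delta v\chi$, where $\chi$ has small support and equals $1$ near $(x_a,0)$. Fix a small $\delta_0>0$. For $|\delta|\le2\delta_0$ the fiber critical set of $f_\delta$ is $\{v^2+|x-x_a|^2=\delta\}$. Near this set we have
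\begin{equation}\label{eq:A2}
f_\delta-\varphi=\tfrac13v^3-\delta v+|w|^2,\qquad w=\sqrt{1+v}\,(x-x_a).
\end{equation}
Thus $L_{f_\delta}$ is empty for $\delta<0$ and equals $\{a\}$ for $\delta=0$. For $\delta>0$ it is a small embedded sphere. This sphere is disjoint from $\Lambda$, because the critical values of \eqref{eq:A2} are nonzero.

Put $L_0=L_{f_{\delta_0}}$. Its front consists of two graphs $z_-<z_+$ over $\{|x-x_a|^2<\delta_0\}$, joined along a cusp edge. Let $\Omega=\{z_-(x)<z\le z_+(x)\}\subset M$.

\begin{lemma}\label{lem:eye}
If a standard family $F$ generates $L_0$, then $\cF_F$ is a shift of $\bS_\Omega$. Moreover, $\Hom(\bS_\Omega,\cG)=0$ for every $\cG\in\Sh_\Lambda$.
\end{lemma}

\begin{proof}
By Morse theory the fibers of $U_F$ are contractible off $\Omega$. Over $\Omega$ they are homotopy spheres, and they form a locally constant family. Since $\Omega$ is locally closed and contractible, the first claim follows.

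Let $\widetilde\cF$ be the sheaf on $M\times(-2\delta_0,2\delta_0)$ defined by the path $f_\delta+\beta(v^2)$, and let $\widetilde\cG$ be the pullback of $\cG$. Every $L_{f_\delta}$ is disjoint from $\ms^\infty(\cG)\subset\Lambda\setminus\{a\}$. By \eqref{eq:ss} and (S2), the microsupport of $\sHom(\widetilde\cF,\widetilde\cG)$ contains no nonzero multiple of $d\delta$. Its support is proper over the interval, so its direct image to the interval is locally constant. This direct image vanishes for $\delta<0$, and hence everywhere. Its costalk at $\delta_0$ is a shift of $\Hom(\bS_\Omega,\cG)$.
\end{proof}

\subsection{Wrapping}
Let $H\ge0$ be a smooth function on $J^1(\R^n)$ that vanishes exactly on $\Lambda$ and equals $1$ outside a compact set. Let $\phi_t$ be the flow of the contact vector field on which $p\,dx-dz$ takes the value $H$. Outside a compact set this flow is downward translation, so it extends to $S^*M$. It fixes $\Lambda$ pointwise. Hence the spheres $L_t=\phi_t(L_0)$ are disjoint from $\Lambda$. Let $\widetilde\cF$ be the extension of $\cF_0=\bS_\Omega$ given by (S3), with slices $\cF_t$.

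\begin{lemma}\label{lem:wrap}
The continuation map $\cF_0\to\cF_T$ is null-homotopic for some $T>0$.
\end{lemma}

\begin{proof}
The coordinate $p$ is bounded on $\bigcup_tL_t$, say by $\rho$. So $\ms(\widetilde\cF)$ lies in the closed cone
\[
Z=\{\lambda(p\,dx-dz-H\,dt):\lambda\ge0,\ |p|\le\rho\},
\]
which is invariant under translation in $t$. Let $\widetilde\cG$ be the colimit, along continuation maps, of the pullbacks of $\widetilde\cF$ by $t\mapsto t+i$ for $i=0,1,2,\dots$. By (S1), $\ms(\widetilde\cG)\subset Z$. The slices of $\widetilde\cG$ are $\colim_i\cF_{t+i}$, and by cofinality the continuation maps between them are equivalences. Hence $\widetilde\cG$ is the pullback of $\cG=\colim_i\cF_i$, and its microsupport has no $dt$-component. It follows that $H=0$ on $\ms^\infty(\cG)$. In other words, $\cG\in\Sh_\Lambda$.

Since $H>0$ on $L_0$, we have $L_{t_0}\cap L_0=\emptyset$ for small $t_0>0$. By (S2), the continuation map $\cF_0\to\cF_{t_0}$ comes from a class in $\pi_0\Gamma(\cF_0^\vee\otimes\cF_{t_0})$. The functor $\Gamma(\cF_0^\vee\otimes-)$ preserves colimits, because $\cF_0$ has compact support. So (S2) and Lemma \ref{lem:eye} give
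\[
\colim_i\Gamma(\cF_0^\vee\otimes\cF_i)=\Gamma(\cF_0^\vee\otimes\cG)=\Hom(\cF_0,\cG)=0.
\]
The class therefore vanishes at some finite time $T$. So does its image in $\pi_0\Hom(\cF_0,\cF_T)$, which is the continuation map.
\end{proof}

\subsection{A null-homotopy of sublevel sets}
We fix this $T$ and represent the wrapping by generating families.

\begin{lemma}\label{lem:lift}
There are integers $j,k$ with $n+k\le2j-2$ and a path of standard families $F_t$ on $\R^n\times\R^k$, $t\in[-1,T]$, smooth on $[-1,0]$ and on $[0,T]$, with the following properties.
\begin{enumerate}
\item For $t\ge0$, the family $F_t$ generates $L_t$, we have $\partial_tF_t\le0$, and the fibers of $U_{F_t}$ over $\{z>z_*\}$ are $(j-1)$-connected.
\item For $t\le0$, put $\delta=(1+t)\delta_0$. In fiber coordinates that do not depend on $t$, the fiber critical points of $F_t$ other than $y_*$ are those of $f_\delta+\mathcal Q$, and the two functions agree on a fixed neighborhood of these points. Here $\mathcal Q$ is a nondegenerate quadratic form in additional variables.
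\end{enumerate}
\end{lemma}

\begin{proof}
We use Chekanov's homotopy lifting theorem \cite{Ch}, in the form \cite[Proposition 3.14]{ST} over the base $S^n$. It gives a path of generating families for $L_t$, $t\in[0,T]$, that starts at a stabilization $f_{\delta_0}(x,v)+\mathcal Q(u)$ and is constant outside a compact set. For $t\le0$ we continue it by $f_\delta+\mathcal Q$. Add $j$ further variables to $u$, with negative squares in $\mathcal Q$. The number of fiber variables is then $j$ plus a constant, so $n+k\le2j-2$ for large $j$.

Each function now has the form $v+\mathcal Q(u)+b_t$, where $b_t$ vanishes for large $|v|$ and is bounded together with its first derivatives. Multiply $b_t$ by $\chi(u/\rho)$, where $\chi$ has compact support and equals $1$ on the unit ball. For large $\rho$ this does not change the fiber critical points, since $|d\mathcal Q|$ is large where $|u|\geq\rho$. In the coordinates $y=(v+\mathcal Q(u),u)$ we obtain functions $F_t=y_1+b_t$ with $b_t$ compactly supported.

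For $t\ge0$ we have $\partial_tF_t=-H<0$ at the fiber critical points. Let $\chi(y)\ge0$ have compact support and equal $1$ on the supports of all $b_t$. By compactness,
\[
\partial_tF_t-C\chi|\nabla_yF_t|^2\le0
\]
for large $C$. Composing $F_t$ with the flow of $-C\chi\nabla_yF_t$, started at $t=0$, therefore makes the path nonincreasing. Finally add $\beta(|y|^2)$ to make the families standard.

At every fiber critical point other than $y_*$ the Hessian has at least $j$ negative eigenvalues. This persists under small Morse perturbations. Hence each nonempty regular sublevel set is obtained from a ball by attaching cells of dimension at least $j$. The fibers of $U_{F_t}$ are increasing unions of such sets, so they are $(j-1)$-connected.
\end{proof}

The next lemma is the only place where the coefficients have to be the sphere spectrum.

\begin{lemma}\label{lem:null}
For every $\eps>0$ there is a smooth homotopy $g_\theta\colon\R^n\times\R^k\to\R^k$ with $g_0(x,y)=y$, $g_1(x,y)=y_*$ and
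\[
F_T(x,g_\theta(x,y))-\eps<F_0(x,y).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:eye}, formula \eqref{eq:ss} and the uniqueness in (S3), the sheaf of the path $F_t$, $t\in[0,T]$, is a shift of $\widetilde\cF$. (To apply (S3), reparametrize time so that the path is stationary near its ends.) By Lemma \ref{lem:wrap}, the inclusion $U_{F_0}\subset U_{F_T}$ induces the zero map $\cF_{F_0}\to\cF_{F_T}$.

Define $\kappa\colon\R^n\times\R^k\to\{z>z_*\}$ by $\kappa(x,y)=(x,F_0(x,y)+\eps)$. The maps $g$ that satisfy the required inequality are exactly the sections of $\kappa^*U_{F_T}$. The section $g_0$ factors through $\kappa^*U_{F_0}$, so its class in $\pi_0\Gamma(\kappa^*\cF_{F_T})$ is zero. Since $n+k\le2j-2$, Lemma \ref{lem:freud} gives a continuous homotopy from $g_0$ to $g_1$. The inequality is open, so the homotopy can be made smooth.
\end{proof}

\subsection{Cones}
From now on $x$ lies in the compact ball $B$. All functions on $B\times\R^l$ in this subsection are proper and bounded below, uniformly in any parameters. Such a function $G$ is \emph{admissible} if $L_G\cap\Lambda=\emptyset$. Only the fiber critical points in $\{G\le c\}$ matter for this condition.

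An \emph{ordered pair} is a pair of functions $(F^+,F^-)$ with $F^-<F^+$ on the compact set $\{F^+\le c\}$. Given a compact family of ordered pairs, choose $\eta>0$ small and $D>c$ large, and put $F^\circ=F^+-\eta$ and $E=|y|^2-D$. Then
\begin{equation}\label{eq:order}
F^-\le F^\circ\quad\text{and}\quad E\le F^\circ\qquad\text{on }\{F^\circ\le c\}.
\end{equation}
Let $\chi(s)$ be nondecreasing, equal to $0$ for $s\le1/3$ and equal to $1$ for $s\ge2/3$. We define a function with one more fiber variable $s$ by
\[
\Cone(F^+,F^-)=F^\circ+\chi(s)(F^--F^\circ)+\chi(-s)(E-F^\circ)+\eta(s^2-1)^2.
\]

\begin{lemma}\label{lem:cone}
\begin{enumerate}
\item The fiber critical points of $\Cone(F^+,F^-)$ with value at most $c$ lie at $s=0,1,-1$, where the function equals $F^+$, $F^-$ and $E$ respectively. In particular, the cone is admissible if $F^+$ and $F^-$ are.
\item Suppose that $F-\eps'$ is admissible for all $\eps'\in[0,\eps]$, and that $\eta\le\eps$. Then $\Cone(F,F-\eps)$ is connected to $|y|^2+s^2-D$ through admissible functions.
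\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider a point with $s\ge0$ at which the cone is at most $c$. Then $\min(F^\circ,F^-)\le c$, so $F^-\le F^\circ$ by \eqref{eq:order}. The $s$-derivative is
\[
\chi'(s)(F^--F^\circ)+4\eta s(s^2-1).
\]
It is negative for $0<s<1$ and positive for $s>1$. The case $s\le0$ is symmetric. The function $E$ is admissible because $D>c$.

(2) First raise the second entry to $F-\eta=F^\circ$. The cone becomes
\[
F^\circ+\chi(-s)(E-F^\circ)+\eta\,\psi(s),\qquad\psi(s)=(s^2-1)^2.
\]
Deform $\psi$ on $\{s>-1/3\}$ so as to cancel its critical points $0$ and $1$, keeping the critical values in $[0,1]$. During this deformation the fiber critical points with $s\geq-1/3$ are those of functions $F-\eps'$ with $0\le\eps'\le\eta$. So admissibility is preserved.

Now $\psi$ has the single critical point $s=-1$. Deform $F^\circ$ linearly to $E$. As in (1), every fiber critical point with value at most $c$ has $s=-1$, where the function equals $E$. We arrive at $E+\eta\psi(s)$. A translation in $s$ and a linear interpolation take this to $E+s^2$.
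\end{proof}

\begin{proposition}\label{prop:path}
Let $l=2k+1$. There is a path of functions $G_\tau$ on $B\times\R^l$, $\tau\in[0,1]$, with the following properties. The function $G_0$ is the squared fiber norm minus a constant $D>c$. For $\tau<1$, $G_\tau$ is admissible. For $\tau$ near $1$ we have
\begin{equation}\label{eq:normal}
G_\tau-\varphi=\tfrac13v^3-\delta v+\mathcal Q(w),\qquad\delta=1-\tau,
\end{equation}
in fixed local coordinates $(v,w)$ centered at a point of $\{x_a\}\times\R^l$, with $\mathcal Q$ a nondegenerate quadratic form.
\end{proposition}

\begin{proof}
Choose $\eps>0$ such that $F_t-\eps'$ is admissible for all $t\in[0,T]$ and $\eps'\in[0,\eps]$. Let $g_\theta$ be as in Lemma \ref{lem:null}. We describe a path of ordered pairs on $B\times\R^k_y\times\R^k_u$. It depends on a large constant $A$ and a small constant $\mu>0$. We omit $x$ from the notation.

In the first four stages $F^+=F_0(y)+A|u-y|^2$ is fixed, and $F^-$ runs through
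\begin{align*}
&F_0(y)-\eps+A'|u-y|^2, &&A'\text{ from }A\text{ to }\mu,\\
&F_0(y+\theta(u-y))-\eps+\mu|u-y|^2, &&\theta\text{ from }0\text{ to }1,\\
&F_0(u)-\eps+\mu|\theta u-y|^2, &&\theta\text{ from }1\text{ to }0,\\
&F_t(u)-\eps+\mu|y|^2, &&t\text{ from }0\text{ to }T.
\end{align*}
In the last two stages $F^-=F_T(u)-\eps+\mu|y|^2$ is fixed, and $F^+$ runs through
\begin{align*}
&F_0(y)+A|u-g_\theta(y)|^2, &&\theta\text{ from }0\text{ to }1,\\
&F_t(y)+A|u-y_*|^2, &&t\text{ from }0\text{ to }-1.
\end{align*}

We check that these pairs are ordered. In the first stage this is clear. In general, on $\{F^+\le c\}$ the point $(x,y)$ stays in a compact set independent of $A$. The point $u$ is within $O(A^{-1/2})$ of $y$, $g_\theta(y)$ or $y_*$, according to the stage. So for large $A$ and small $\mu$ it suffices to have the strict inequalities
\begin{align*}
F_t(y)-\eps&<F_0(y)\quad(t\ge0),\\
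F_T(g_\theta(y))-\eps&<F_0(y),\\
z_*-\eps&<F_t(y)\quad(t\le0).
\end{align*}
They hold by Lemma \ref{lem:lift}, by Lemma \ref{lem:null}, and because $z_*$ is the minimum of $F_t$.

After a change of fiber coordinates, each function in the list is $F_t$ with $t\le0$, or $F_t-\eps$ with $t\ge0$, plus a positive definite form in the other variables. So all of them are admissible, except for $F^+$ at the final time $t=-1$. By Lemma \ref{lem:cone}(1) the same holds for the cones. The first pair is $(F^+,F^+-\eps)$, so Lemma \ref{lem:cone}(2) connects its cone to $G_0$.

Near $s=0$ the cone equals $F^+-2\eta s^2+\eta s^4$. In the last stage, Lemma \ref{lem:lift}(2), formula \eqref{eq:A2} and the Morse lemma in the variable $s$ give \eqref{eq:normal}, after a reparametrization of the path.
\end{proof}

\subsection{Proof of the main theorem}
The following criterion is proved in Section \ref{sec:chart}.

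\begin{proposition}\label{prop:criterion}
Let $\Lambda'\subset J^1(\R^N)$, $N\ge3$, be compact, and suppose that $\Lambda'=j^1\varphi$ near a point $a'$. Let $G_\tau$, $\tau\in[0,1]$, be a path of functions on $\R^N$ such that
\begin{enumerate}
\item $p_1<\partial G_0/\partial q_1$ on $\Lambda'$;
\item $j^1G_\tau\cap\Lambda'=\emptyset$ for $\tau<1$;
\item formula \eqref{eq:normal} holds for $\tau$ near $1$, in coordinates centered at the base point of $a'$.
\end{enumerate}
Then the sheet of $\Lambda'$ through $a'$ is loose.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:sheet}]
Take the path of Proposition \ref{prop:path}. Compose it with a nondecreasing function that is the identity on $(-\infty,c+1]$ and is constant on $[c+2,\infty)$. The resulting functions extend smoothly to $B\times S^l$. Here $\R^l\subset S^l$ by stereographic projection from the pole $r_1=1$. Regard $B\times S^l$ as a subset of $\R^N$, $N=n+l$, as in the definition of the front spin. Extend the functions to $\R^N$ by a cutoff in $x$ that equals $1$ near the base projection of $\Lambda$. Conditions (2) and (3) of Proposition \ref{prop:criterion} then hold for $\Lambda'=\Sigma_l\Lambda$.

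To obtain (1), we precede the path by the linear interpolation from $Ar_1$ to $G_0$, with $A$ large. Let $x$ be in the base projection of $\Lambda$. On the sphere $\{x\}\times S^l$ both functions are nondecreasing functions of $r_1$. Both are less than $-c$ at one pole and greater than $c$ at the other. So on this sphere the interpolating functions have no critical values in $[-c,c]$, and their $1$-jets miss $\Sigma_l\Lambda$.

By Proposition \ref{prop:criterion} the sheet $\Sigma_lS$ is loose. By Lemma \ref{lem:spin}, so is $S\times\R^{l+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:sheet} shows that (1) implies (2). Lemma \ref{lem:spin} and (L2) show that (2) and (3) are equivalent and persist for large $k$.

Assume (3) and let $\cG\in\Sh_\Lambda$. Its pullback by $x_1=|r|$ lies in $\Sh_{\Sigma_k\Lambda}$ and has the same microstalk. By (L3), $\Sigma_k\Lambda$ is isotopic to a Legendrian whose front is as in Lemma \ref{lem:fish}. That lemma, together with (S1) and (S3), shows that the microstalk vanishes everywhere. So $\ms^\infty(\cG)=\emptyset$, and $\cG$ is constant.
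\end{proof}

\begin{remark}
The same proof applies to links. A component $S$ of a closed Legendrian link $\Lambda$ is stably loose in the complement of the other components if and only if $S\cap\ms^\infty(\cG)=\emptyset$ for all $\cG\in\Sh_\Lambda$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:morava}]
The microstalk functor on $\Sh_\Lambda$ is corepresentable \cite{GPS,Ku}. It is zero if and only if $\Al(\Lambda)=0$, that is, if and only if $1\in\pi_0\Al(\Lambda)$ is nilpotent. Nilpotence in the homotopy of a ring spectrum is detected by $MU$ \cite[Theorem 1]{DHS}, and also by the Morava $K$-theories \cite[Theorem 3]{HS}. The last statement is the Hurewicz theorem.
\end{proof}

\section{Construction of the loose chart}\label{sec:chart}

In this section we prove Proposition \ref{prop:criterion}. Let $P\subset J^1(\R^N)$ be the zero section and let $Y=J^1(\R^N)\setminus P$. We will re-embed $Y$ in a way that puts a zigzag into a small meridian of $P$. Such a re-embedding cannot change a Legendrian that lies in a ball in $Y$.

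\subsection{Geometry of the complement of the zero section}
Put $\bar z=z-p\cdot q$, so that the contact form is $d\bar z+q\,dp$. We call the projection to $(p,\bar z)$ the \emph{dual front}. The zero section $P$ is the fiber of this projection over the origin. If $g(p)$ has $0$ as a regular value, let $\mathcal C(g)$ be the embedded Legendrian with dual front
\[
\{\bar z=\pm g(p)^{3/2},\ g(p)\ge0\}.
\]
It is disjoint from $P$ if and only if $g(0)\neq0$. For $\lambda>0$, the \emph{meridian} $m_\lambda$ is the sphere of this form with dual front
\[
\bar z=\pm\tfrac13\lambda^2\bigl(1-|p|^2/\lambda^2\bigr)^{3/2}.
\]

\begin{lemma}\label{lem:complement}
There is a contactomorphism $Y\cong S^*(\R^N\times\R_{>0})$ that takes $m_\lambda$ to the fiber over $(0,\lambda)$.
\end{lemma}

\begin{proof}
For $b\in\R^N$, $\lambda>0$ and $(u,t)\in S^N\subset\R^N\times\R$, put
\[
(q,p,z)=\bigl(b+\lambda tu,\ \lambda u,\ \lambda^2(t-\tfrac23t^3)\bigr).
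\]
The quotient $z/|p|^2=(t-\frac23t^3)/(1-t^2)$ has positive derivative on $(-1,1)$, and $z\ne0$ at $t=\pm1$. Hence this formula defines a diffeomorphism onto $Y$. A computation gives
\[
dz-p\,dq=\lambda\bigl((t-\tfrac13t^3)\,d\lambda-u\cdot db\bigr),\qquad\bar z=\tfrac13\lambda^2t^3-\lambda u\cdot b.
\]
The map that sends $(u,t)$ to the ray through $(-u,t-\frac13t^3)$ is a diffeomorphism of spheres. This gives the contactomorphism, and setting $b=0$ gives $m_\lambda$.
\end{proof}

We also use the hodograph contactomorphism
\[
S^*\R^{N+1}\to J^1(S^N),\qquad(b,\omega)\mapsto\bigl(\omega,\ b-\langle b,\omega\rangle\omega,\ \langle b,\omega\rangle\bigr).
\]
It takes the fiber over $b$ to the $1$-jet of the linear function $\langle b,\cdot\rangle$. In particular $Y\cong J^1(S^N)$.

\subsection{A family of disjoint zigzags}
Identify the complement of the poles in $S^N$ with $\R\times S^{N-1}$. Then $J^1(\R)\times T^*S^{N-1}$ is an open subset of $J^1(S^N)$.

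\begin{lemma}\label{lem:zigzag}
There are a contact embedding $e_0\colon S^*\R^{N+1}\to J^1(S^N)$, points $b_0,b_1\in\R^{N+1}$ and a zigzag $\gamma\subset C$ with the following property. The image of the fiber over $b_0$ is disjoint from $C\times T^*S^{N-1}$, and the image of the fiber over $b_1$ meets this set in $\gamma\times S^{N-1}$.
\end{lemma}

\begin{proof}
For $0<s\le1$ consider the Legendrian curve
\[
\gamma_s(t)=(x,p,z)=\Bigl(t^3-3st,\ t^2-s,\ 3\int_0^t(\tau^2-s)^2\,d\tau\Bigr)
\]
in $J^1(\R)$. Its front has two cusps, at $|x|=2s^{3/2}\leq 2$. It has no double points, since $z$ is strictly increasing.

These curves are pairwise disjoint. Indeed, the sign of $z$ determines the sign of $t$. Moreover $x=3pt-2t^3$. For fixed $p$ this is strictly decreasing in $t$ on each component of $\{t^2>p\}$. So a point of $\gamma_s$ determines $t$, and then also $s$. We also have
\begin{equation}\label{eq:variation}
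\partial_sz-p\,\partial_sx=t^3+3st.
\end{equation}

Over $\{|x|\ge3\}$ the curve $\gamma_s$ is the $1$-jet of a function $\zeta_s$, and $\partial_s\zeta_s\ne0$ by \eqref{eq:variation}. Replace $\zeta_s$ by $\zeta_s\circ\varrho$, where $\varrho$ is nondecreasing, equal to the identity near $[-3,3]$, and locally constant for $|x|\ge4$. The product of the modified curve with $S^{N-1}$ closes up over the poles. We get pairwise disjoint Legendrian spheres $\Gamma_s\subset J^1(S^N)$, $0<s\le1$.

The dilation $(x,p,z)\mapsto(s^{3/2}x,sp,s^{5/2}z)$ takes $\gamma_1$ to $\gamma_s$, and $\gamma_1$ misses the origin. So for a small value $s_0$ there is a box $C$ around the origin that meets $\gamma_{s_0}$ in a zigzag and is disjoint from $\gamma_1$.

Parametrize $\Gamma_1$ by $S^N$ so that $\{t=0\}$ is the equator. Identify a neighborhood of $\Gamma_1$ with a neighborhood of the zero section in $J^1(S^N)$. For $s$ near $1$, the sphere $\Gamma_s$ becomes the $1$-jet of a function $h_s$. By \eqref{eq:variation}, $h_s/(1-s)$ converges smoothly, as $s\to1$, to a function $h$ that vanishes transversely and exactly along the equator. Let $\ell$ be a linear function with the same zero set and the same signs as $h$. For $s$ near $1$, zero is a regular value along the linear paths from $h_s$ to $(1-s)h$ and from $(1-s)h$ to $(1-s)\ell$. Hence $j^1((1-s)\ell)$ is isotopic to $\Gamma_s$ in the complement of $\Gamma_1$, and therefore also to $\Gamma_{s_0}$. Extend this isotopy to an ambient contact isotopy supported away from $\Gamma_1$, and let $\Psi$ be its time-one map.

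The hodograph map embeds the cosphere bundle of a small open ball as a neighborhood of $\Gamma_1$. Both $\Gamma_1$ and $j^1((1-s)\ell)$ are fibers. Compose this embedding with $\Psi$, and identify the open ball with $\R^{N+1}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:criterion}}
Call a compact subset of $Y$ \emph{local} if it lies in the interior of a contact embedded standard closed ball in $Y$. Contactomorphisms of $Y$ preserve this property. By the contact disk theorem \cite[Theorem 2.6.7]{Ge}, any two contact embeddings of such a ball into $J^1(\R^N)$ differ by a contactomorphism of $J^1(\R^N)$. This has the following consequence.
\begin{itemize}
\item[$(*)$] Near a local set, any contact embedding $e\colon Y\to J^1(\R^N)$ agrees with a contactomorphism of $J^1(\R^N)$.
\end{itemize}

\emph{Step 1: the set is local.}
Put $\Lambda_\tau=\Lambda'-j^1G_\tau$. By (1), $\Lambda_0$ lies in the half-space $\{p_1<0\}\subset Y$. Adding $j^1q_1$ turns this half-space into $\{p_1<1\}$. Inside the latter, the dilations $(q,p,z)\mapsto(\lambda q,\lambda p,\lambda^2z)$ shrink any compact set into a small ball. By isotopy extension, $\Lambda_0$ is local.

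By (2), the sets $\Lambda_\tau$ with $\tau<1$ lie in $Y$. They are images of $\Lambda_0$ under a contact isotopy, which can be cut off to have compact support in $Y$. So they are all local.

\emph{Step 2: splitting off a meridian.}
Take $\tau$ near $1$, so that $\delta=1-\tau$ is small. By (3), we may apply a diffeomorphism of $\R^N$ so that, in a neighborhood $O$ of the origin that is independent of $\delta$, the set $\Lambda_\tau$ is the $1$-jet of
\[
\tfrac13v^3-\delta v-\mathcal Q(w),\qquad q=(v,w).
\]
Here we have replaced $v$ by $-v$. The dual front is given by
\[
p_1=v^2-\delta,\qquad\bar z=-\tfrac23v^3+\mathcal Q^*(p_2,\dots,p_N)
\]
for a quadratic form $\mathcal Q^*$. The contactomorphism $(q,p,\bar z)\mapsto(q+\nabla\mathcal Q^*,p,\bar z-\mathcal Q^*)$ preserves $P$. After applying it, $\Lambda_\tau\cap O=\mathcal C(g)\cap O$, where $g$ is a positive multiple of $p_1+\delta$. So the origin of the dual front lies just inside a cusp edge. Replacing $\Lambda_\tau$ by its image changes neither its locality nor the looseness of its sheets.

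We now modify the domain $\{g\ge0\}$ inside the ball $\{|p|<4\delta\}$. We use defining functions with bounded gradient. Then $\mathcal C(g)$ changes only within distance $O(\sqrt\delta)$ of the origin, and we fix $\delta$ so small that this happens inside $O$.

First push the boundary of the half-space $\{p_1\ge-\delta\}$ across the origin, so that the domain no longer contains it. This turns $\Lambda_\tau$ into a compact set $K\subset Y$. Use Lemma \ref{lem:complement}, and identify the base $\R^N\times\R_{>0}$ with $\R^{N+1}$ by means of $\log\lambda$. Then $K$ lies over some closed ball $B_K$. For small $\lambda$, the meridian $m=m_\lambda$ is the fiber over a point outside $B_K$, and the ball $\{|p|\le\lambda\}$ is disjoint from the modified half-space. Let $\sigma\subset Y$ be the segment of the positive $p_1$-axis that joins the cusp edge of $m$ to the cusp edge of $K$.

Join the ball $\{|p|\le\lambda\}$ to the modified half-space by a neck of width $\nu$ along $\sigma$. The resulting set $\Lambda^\nu$ is the cusp connected sum of $K$ and $m$, as in \cite{EES}. It agrees with $K\cup m$ outside a neighborhood of $\sigma$ that shrinks to $\sigma$ as $\nu\to0$. The new domain is isotopic to the original half-space through domains that contain the origin in their interior. Hence $\Lambda^\nu$ is isotopic to $\Lambda_\tau$ by a contact isotopy supported in $O\setminus P$. In particular, $\Lambda^\nu$ is local. It remains to show that, for some $\nu$, its modified sheet is loose.

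\emph{Step 3: re-embedding.}
Let $e_0,b_0,b_1,C,\gamma$ be as in Lemma \ref{lem:zigzag}, and let $\Delta=C\times S^{N-1}$. This is a compact set of dimension $N+2$. The images of the fibers over a neighborhood of $b_0$ are disjoint from $\Delta$. Choose a diffeomorphism of $\R^{N+1}$ that takes $B_K$ into this neighborhood and takes the base point of $m$ to $b_1$. Composing its lift with $e_0$ gives a contact embedding
\[
e\colon Y\to J^1(S^N)\cong Y\subset J^1(\R^N)
\]
with
\begin{equation}\label{eq:position}
e(K)\cap\Delta=\emptyset,\qquad e(m)\cap(C\times T^*S^{N-1})=\gamma\times S^{N-1}.
\end{equation}

We may also assume that $e(\sigma)\cap\Delta=\emptyset$. Indeed, a contact isotopy that is supported near $e(m)$ and preserves $e(m)$ moves the endpoint of $e(\sigma)$ off $\Delta$. Since $1+(N+2)<2N+1$, a generic contact isotopy supported away from $e(K\cup m)$ then moves the rest of the arc off $\Delta$. Neither isotopy affects \eqref{eq:position}.

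Choose a compact neighborhood $U\subset T^*S^{N-1}$ of the zero section such that $C\times U$ is disjoint from $e(K\cup\sigma)$. For small $\nu$ we get
\[
e(\Lambda^\nu)\cap(C\times U)=\gamma\times S^{N-1}.
\]
By (L1), this sheet of $e(\Lambda^\nu)$ is loose. By $(*)$, so is the corresponding sheet of $\Lambda^\nu$. Hence the sheet of $\Lambda'$ through $a'$ is loose. \qed

\section{Flexibility of Weinstein domains}\label{sec:weinstein}

In this section we apply Theorem \ref{thm:sheet} to the core of a Weinstein domain. We do not distinguish between a domain and its completion. Liouville fields are assumed to be Morse--Smale, with the critical points of top index on the highest critical level.

\subsection{Microsheaves}
By \cite[Theorem 1.1]{NS}, a stable polarization of a contact manifold determines a sheaf of categories of microsheaves of spectra. A stable framing gives such a polarization. The construction is compatible with open embeddings. On a cosphere bundle with its fiber polarization, a sheaf $\cG$ gives a microsheaf with support $\ms^\infty(\cG)$, and every germ of a microsheaf arises in this way. If $X$ has core $\core$, then $\mSh(X)$ is the category of microsheaves on $X\times\R$ supported on $\core\times\{0\}$. We use two further properties.

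\begin{itemize}
\item[(N1)] Microsheaves on $X\times J^1(Q)$ supported on $\core\times Q$ are local systems on $Q$ with values in $\mSh(X)$. For a disk this stabilization property is part of the construction in \cite{NS}, and the general case follows by gluing.
\item[(N2)] The category $\mSh(X)$ is invariant under Weinstein homotopy \cite[Theorem 1.3]{NS}.
\end{itemize}

The next lemma is the expected vanishing theorem. We include a proof because we need it over the sphere spectrum.

\begin{lemma}\label{lem:vanish}
Let $W$ be a stably polarized flexible Weinstein domain of dimension $2d\ge6$. Then $\mSh(W)=0$. Hence $\mSh(X)=0$ for every Weinstein subdomain $X\subset W$.
\end{lemma}

\begin{proof}
By (N2) we may assume that the top handles are attached along a loose link, and that $W$ has a single minimum, near which it is the standard $\C^d$. The unstable manifold of the minimum is dense, so we may also assume that it meets every attaching sphere of a top handle.

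Near the minimum, the core is the cone over a compact union of isotropic submanifolds $\Lambda\subset S^{2d-1}\subset\R^d_x\times\R^d_p$. Generically $x\neq0$ on $\Lambda$, so $\Lambda$ lies in $\{x\ne0\}\cong J^1(S^{d-1})$. Its front is a closed set of measure zero. After small local isotopies, each attaching sphere therefore has a smooth piece of front that avoids the rest of the front. Modify the link in these pieces as in (L3). This changes $W$ by a Weinstein homotopy.

In $\C^d\times\R\cong J^1(\R^d)$ the core is
\[
\{(rx,rp,\tfrac12r^2x\cdot p):(x,p)\in\Lambda,\ r\ge0\}.
\]
It has only one point over the origin of $\R^{d+1}$. By the refined microlocal cutoff lemma \cite[Proposition 5.2.3]{KS}, an object of $\mSh(W)$ is represented near this point by a sheaf, defined near the origin, whose microsupport lies in the core. Away from the origin, the front of the core is the front of $\Lambda$ times an interval. By Lemma \ref{lem:fish}, the microstalk vanishes on each top-dimensional stratum of the core. So the object is supported on subcritical isotropic strata. It is then zero, as one sees by enlarging these strata locally to Legendrians, in order of decreasing dimension, and using (S1).

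Finally, the core of a subdomain is a closed subset of the core of $W$, so its microsheaves form a full subcategory of $\mSh(W)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weinstein}}

\begin{lemma}\label{lem:product}
Suppose that the top handles of a Weinstein domain $X'$ are attached along a link $\Lambda'\subset V$, and that $\Lambda'\times\R^k$ is a loose link in $V\times T^*\R^k$. Then $X'\times T^*S^k$ is flexible.
\end{lemma}

\begin{proof}
Give $T^*S^k$ the usual Weinstein structure with one minimum and one maximum on the zero section \cite[Section 11.4]{CE}. Its Liouville form differs from the canonical one by $df$, where $f$ vanishes on the zero section. The hypersurface $V\times T^*S^k$ is transverse to the Liouville field of the product. Following the Reeb flow of $V$ for time $f$ identifies its contact structure with the standard one, and this identification fixes $V\times S^k$.

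The critical points of top index in the product are pairs of critical points of top index. We place them on the highest level. Let $\R^k\subset S^k$ be the complement of the minimum. The Liouville flow embeds $V\times T^*\R^k$ as an open subset of the level set just below these critical points. The attaching link meets this subset in $\Lambda'\times\R^k$, so it is loose.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weinstein}]
Suppose first that $\mSh(X)\ne0$. By (N1), constant local systems show that $\mSh(X\times T^*Q)\ne0$ for every closed $Q$. By Lemma \ref{lem:vanish}, $X\times T^*Q$ is not a subdomain of a flexible domain over which its polarization extends. (In dimensions below six, flexible means subcritical, and the end of that proof applies.) This proves both ``if'' statements.

Now suppose that $\mSh(X)=0$. Let $\dim X=2n$, fix $m\ge3$, and put $N=n+m$. The manifold $T^*S^{m+1}$ is obtained from $\C^{m+1}$ by attaching a handle along the standard unknot $S^m\subset S^{2m+1}$. So $X\times T^*S^{m+1}$ is obtained from the subcritical domain $W_0=X\times\C^{m+1}$ by attaching a Weinstein cobordism $W'$. The stable manifolds of $W'$ meet $\partial W_0$ in the compact set
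\[
\Lambda=\core\times S^m\subset X\times S^{2m+1}\subset\partial W_0.
\]

We complete $W_0$ to a ball by subcritical handles. The domain $W_0$ has dimension $2N+2$ and a spine of dimension at most $n$. By immersion theory and general position, its framing is induced by a smooth embedding into a ball in $\C^{N+1}$. Let $W''$ be the complementary cobordism. It is $(2N-n)$-connected relative to the outer sphere. So it can be built from $\partial W_0$ with handles of index at most $\max(n+1,3)\le N$. By the existence theorem \cite[Theorem 13.1]{CE}, $W''$ has a subcritical Weinstein structure in the almost complex class induced from $\C^{N+1}$. By the uniqueness theorem \cite[Theorem 14.5]{CE}, $W_1=W_0\cup W''$ is homotopic to the standard ball. If $X$ is contractible, then $W_0$ is already a ball by the $h$-cobordism theorem, and we take $W''$ to be trivial.

The stable manifolds of $W''$ meet $\partial W_0$ in a set of dimension at most $N-1$. By general position this set is disjoint from $\Lambda$. So $W'$ and $W''$ can be attached in either order. Let $X'$ be the result of attaching both. It is obtained from $X\times T^*S^{m+1}$ by subcritical handles, and the framing extends over them. It is also obtained from the ball $W_1$ by attaching the handles of $W'$ along $\Lambda$.

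Remove a point from $\partial W_1=S^{2N+1}$, so that $\Lambda\subset J^1(\R^N)$. Since $J^1(\R^N)$ is contractible, its fiber polarization agrees with the one given by the framing. Let $\cG\in\Sh_\Lambda$. By (N1), the microsheaf of $\cG$ restricts on $\core\times D^m$, for any disk $D^m\subset S^m$, to an object of $\mSh(X)=0$. Hence $\ms^\infty(\cG)=\emptyset$. By Theorem \ref{thm:sheet}, every sheet of $\Lambda$ is stably loose.

Let $S_1,\dots,S_r\subset\core$ be the stable manifolds of the critical points of index $n$, and let $\core_0$ be the rest of the core. Each $S_i\times S^m$ is an open subset of a sheet of $\Lambda$. By (L2), for large $k$ there are loose charts that meet $\Lambda\times\R^k$ only in $S_i\times S^m\times\R^k$, one for each $i$. Translations in $\R^k$ make these charts pairwise disjoint.

Let $V$ be the level set of $X'$ just below its critical points of top index, and let $\Lambda'\subset V$ be their attaching link. The Liouville flow embeds $\partial W_1\setminus(\core_0\times S^m)$ into $V$. The preimage of $\Lambda'$ is $\bigcup_iS_i\times S^m$. So $\Lambda'\times\R^k$ is a loose link, and $X'\times T^*S^k$ is flexible by Lemma \ref{lem:product}.

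This domain is obtained from $X\times T^*(S^{m+1}\times S^k)$ by attaching the products of the handles of $W''$ with those of $T^*S^k$. These handles are subcritical, and the framing extends over them. If $X$ is contractible, there are none.
\end{proof}

Lemma \ref{lem:vanish} and Theorem \ref{thm:weinstein} combine to give a statement in which no invariant appears.

\begin{corollary}
Let $X$ be a contractible Weinstein subdomain of a stably polarizable flexible Weinstein domain of dimension at least six. Then $X\times T^*Q$ is flexible for some product of two spheres $Q$. \qed
\end{corollary}

\end{document}
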